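\documentclass[11pt,oneside]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\title{\bf Superstring Amplitudes in Every Genus\\ from the Super Mumford Form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We evaluate the chiral superstring amplitude of $n\ge 2$ massless Neveu--Schwarz states in every genus $g\ge 2$. That is, we integrate the super Mumford form, with its vertex operators, over the odd moduli and sum over the even spin structures. The result is a closed formula in the Abelian differentials of the underlying curve. We deduce that, at a general point of moduli space, the two- and three-point amplitudes are total derivatives, and the four-point amplitude is, up to a total derivative, the kinematic factor $t_8F^4$ times an explicit scalar. For $g=2$ this scalar is the one found by D'Hoker and Phong.
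\end{abstract}

\chapter{Introduction}

Superstring perturbation theory asks for integrals over moduli spaces of super Riemann surfaces. Before such an integral becomes a problem about ordinary curves, the odd moduli must be integrated out and the spin structures must be summed. E.~D'Hoker and D.~H.~Phong \cite{DP05} did both in genus two. They found that the amplitudes of two and three massless states vanish, as predicted by E.~Martinec \cite{Mar}, and that the amplitude of four such states is a universal kinematic factor $t_8F^4$ times a simple scalar.

Their method uses the projection of supermoduli space onto its reduced space given by the super period matrix. No projection exists for $g\ge5$ \cite{DW}, nor in fact for any $g\ge 3$ \cite{CDN}. Already in genus three, the two- and three-point functions have been examined using an ansatz for the measure \cite{GSM,MV}, and the proposed four-point amplitude is a conjecture \cite{GMS}. For recent work on the measure itself see \cite{DFS,Don,FKP24}.

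The integrand is built from A.~Voronov's super Mumford isomorphism \cite{Vor},
$$
\mu:\lambda(\oo)^5\xrightarrow{\ \sim\ }\lambda(\omega^{-2}),
$$
where $\omega$ is the relative Berezinian and $\lambda$ is the Berezinian of cohomology. Explicit expressions for $\mu$ were given in \cite{Vor,RSV} and, in the presence of punctures, by D.~Diroff \cite{Dir}. These expressions live on supermoduli space and leave both operations undone.

In this paper we carry out both operations in every genus. One null component of the momenta determines a meromorphic differential $\varphi$ on the curve. Where $\varphi$ has simple zeros $x_a$, it gives supermoduli space distinguished coordinates, and so a local projection $\pr$. For the chiral amplitude $A_L$ attached to the spin structure $L$ we prove
$$
\sum_{L\text{ even}}\pr_*A_L=\pm C_{g,n}\prod_j(k_j^+)^{3/2}\,
\big\langle \PP^+(v_1,\dots,v_{2g-2+n},\varepsilon_1^\perp,\dots,\varepsilon_n^\perp)\big\rangle\, e^{\Phi_0}\,dB\,d\rho .
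$$
Here $e^{\Phi_0}$ is the chiral Koba--Nielsen factor, and $dB\,d\rho$ is the volume form given by the periods of $\varphi$. The tensor $\PP^+$ is a polynomial in the values of Abelian differentials at the zeros and poles of $\varphi$, and the bracket is a finite Wick contraction. From this we deduce the vanishing for $n=2,3$ and the factorization of $t_8F^4$ for $n=4$, in a form that depends on neither the null direction nor the projection.

The shape of the formula has long been expected. The coordinates are the light-cone coordinates of S.~Mandelstam \cite{Man} and N.~Berkovits \cite{Ber88}. Their relation to the covariant theory was studied by functional integral methods in \cite{ADP,Ber93,Ish}. Placing the odd moduli at the zeros of a differential, so that Riemann's identity applies, is the unitary gauge of \cite{LP,DP05}. The tensor $\PP^+$ is modelled on the interaction vertex of the $SU(4)$ Green--Schwarz formalism \cite{GS,RT}. There are also physical arguments in all genera for supersymmetry on supermoduli space \cite{Wit}, and for the vanishing theorems in the pure spinor formalism \cite{Ber04}. What is new here is a proof that starts from the algebraic definition of $\mu$ and fixes the normalization and the sign of every spin structure, together with the removal of the light-cone frame. To our knowledge, the statements for $n\le4$ had been derived in this way only for $g\le2$.

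We treat the even spin structures, which give the parity-even part of the amplitude. Our results concern the chiral integrand at fixed loop momenta, over smooth curves. We prove nothing about the odd spin structures, or about convergence of the remaining integral at the boundary of moduli space.

The main results are Theorems \ref{mainA} and \ref{mainB}. Chapter \ref{prelim} defines the amplitudes. Chapter \ref{odd} integrates over the odd moduli and Chapter \ref{spin} sums over spin structures. Chapter \ref{four} treats $n\le4$ and ends with a comparison to \cite{DP05}. A norm computation and some commutative algebra are left to the Appendix.

\chapter{Chiral Amplitudes and Other Preliminaries}\label{prelim}

Throughout, $g\ge2$ and $n\ge2$. A \emph{numerical constant} is a nonzero number that depends only on $g$ and $n$, up to sign.

Let $C$ be a curve of genus $g$ with canonical bundle $K$ and distinct marked points $z_1,\dots,z_n$. Put $\zz=\sum z_j$, and fix a symplectic basis of cycles $\mathfrak a_I,\mathfrak b_I$ avoiding $\zz$. We write $\omega_I$ for the normalized differentials, $\Omega$ for the period matrix and $E$ for the prime form \cite{Fay}. We also put $\varpi_j=d\log E(\cdot,z_j)$ and $\sB=d\,d'\log E$, and let $\sS=\sS_L$ be the Szeg\H o kernel of a spin structure $L$.

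Let $Y$ be a small open set in the Teichm\"uller space of $(C,\zz)$ on which $H^0(L)=0$ for every even $L$. Let $\mathfrak Y_L$ be the part of super Teichm\"uller space, with $n$ Neveu--Schwarz punctures $Z_j$, lying over $(Y,L)$. Its dimension is $3g-3+n\,|\,2g-2+n$. In superconformal coordinates we write $D=\partial_\theta+\theta\partial_z$.

\section{The Super Mumford Form}\label{mumford}

We recall the construction of $\mu$ \cite{Vor,RSV}; see also \cite[Appendix A]{Dir}. Put $F_j=(\Pi\omega)^j$. A meromorphic section $\nu$ of $F_1$ with divisor $\Delta$ gives
\begin{equation}\label{step}
\lambda(F_j)\otimes\lambda(F_{j-1})^{-1}\cong\Ber(F_j|_\Delta).
\end{equation}
Any trivialization of $F_1$ near $\Delta$ identifies the right sides for different $j$, and the identification does not depend on the trivialization. Serre duality gives $\lambda(F_1)\cong\lambda(\oo)^{-1}$. Together these give $\mu:\lambda(\oo)^5\cong\lambda(F_{-2})$, which is independent of $\nu$.

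Let $\W\cong F_{-2}$ be the sheaf of superconformal vector fields, and $\W'$ the subsheaf of those vanishing at the punctures. The tangent sheaf of $\mathfrak Y_L$ is $H^1(\W')$, so
$$
\Ber\mathfrak Y_L=\lambda(\W')=\lambda(\W)\otimes\bigotimes_j\omega|_{Z_j}.
$$
Here and below, cohomology is taken relative to the base.

Since $H^0(L)=0$, the sheaf $H^0(\oo)$ is free with basis $1$, and $H^1(\oo)$ is free of rank $g|0$ \cite[\S3]{FKP19}. A basis of $H^1(\oo)$ is given by the classes in $H^1(C,\C)$ that vanish on the $\mathfrak a_I$ and are dual to the $\mathfrak b_I$. These bases define a generator $\ee$ of $\lambda(\oo)$. Up to a numerical constant, it is the wedge of the normalized superdifferentials.

\section{Chiral Amplitudes}

Choose superconformal coordinates $u_j|\vartheta_j$ centred at $Z_j$. A \emph{source} $J=(p_I,k_j,\tau_j)$ consists of numbers $p_I$ and $k_j$ with $\sum k_j=0$, and odd constants $\tau_j$. There is an even multivalued function $f_J$, unique up to a constant, such that $df_J$ is single-valued with $\mathfrak a$-periods $2\pi i\,p_I$, and $f_J$ is regular except for the singularities
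$$
f_J=k_j\log u_j+\tau_j\vartheta_j/u_j+f_J^{\rm reg}\qquad\text{near }Z_j .
$$
Fixing branches once and for all, we put
\begin{equation}\label{pairing}
(J',J)=\sum_Ip'_I\oint_{\mathfrak b_I}df_J+\sum_j\big(k_j'\,f_J^{\rm reg}(Z_j)+\tau_j'\,Df_J^{\rm reg}(Z_j)\big).
\end{equation}
On a split curve with its punctures at $\vartheta=0$ we have $f_J=f_0+\vartheta f_1$, where
\begin{equation}\label{split}
df_0=2\pi i\sum_Ip_I\omega_I+\sum_jk_j\varpi_j,\qquad f_1=-\sum_j\tau_j\,\sS(\cdot,z_j).
\end{equation}

Let $V=\C^{10}$ with a nondegenerate symmetric form. The external states are momenta $k_j\in V$ and polarizations $\varepsilon_j\in V$ with
$$
k_j\cdot k_j=k_j\cdot\varepsilon_j=0,\qquad \sum k_j=0,
$$
and the loop momenta are $p_1,\dots,p_g\in V$. With odd variables $\eta_j$ they form a $V$-valued source $J=(p_I,k_j,\eta_j\varepsilon_j)$. The \emph{chiral amplitude} is
\begin{equation}\label{amp}
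A_L=\mu(\ee^5)\prod_j[du_j|d\vartheta_j]\int d^n\eta\; e^{\Phi},\qquad \Phi=\tfrac12\sum_{\iota=1}^{10}(J^\iota,J_\iota).
\end{equation}
A change of the coordinates at $Z_j$ rescales $\eta_j$ and changes $\Phi$ by multiples of $k_j\cdot k_j$, $k_j\cdot\varepsilon_j$ and $\eta_j^2$, all of which vanish. So $A_L$ is a section of $\Ber\mathfrak Y_L$. Written with the super period matrix and the super prime form, it is the chirally split amplitude of \cite{DP89}.

On a split curve as above, $\Phi=\Phi_0-\sum_{i<j}(\eta_i\varepsilon_i)\cdot(\eta_j\varepsilon_j)\,\sS(z_i,z_j)$. Up to a constant depending on the branches,
$$
\Phi_0=\pi i\sum_{I,J}p_I\cdot p_J\,\Omega_{IJ}+2\pi i\sum_{I,j}p_I\cdot k_j\int^{z_j}\omega_I+\sum_{i<j}k_i\cdot k_j\log E(z_i,z_j).
$$
We write $P=2\pi i\sum p_I\omega_I+\sum k_j\varpi_j$, a $V$-valued differential on $C$.

\section{Total Derivatives}\label{total}

Let $\pr:\mathfrak Y_L\to Y$ be a projection. Since $\Phi-\pr^*\Phi_0$ is nilpotent, the fibre integral $\pr_*A_L$ has the form $\alpha\, e^{\Phi_0}$, where $\alpha$ is a holomorphic top form on $Y$ depending polynomially on $p$. We write
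$$
\alpha\, e^{\Phi_0}\equiv\alpha' e^{\Phi_0}
$$
if the difference equals $d(\beta e^{\Phi_0})$ for a holomorphic form $\beta$ that is also \emph{polynomial in $p$}. This is integration by parts at fixed loop momenta. The polynomial condition keeps the relation from being trivial: in the setting of Chapter \ref{four} the quotient is infinite-dimensional, by Lemma \ref{normal}.

The class of $\pr_*A_L$ does not depend on $\pr$. Indeed, in coordinates $y$ on $Y$, a second projection is $y+h$ with $h$ nilpotent. Taylor's formula gives $\pr'_*A_L=\sum_\gamma(-\partial_y)^\gamma\pr_*(h^\gamma A_L)/\gamma!$, and the terms with $\gamma\ne0$ are total derivatives of the required kind. If $\pr'$ depends holomorphically on parameters, then so does $\beta$.

\chapter{Integration over the Odd Moduli}\label{odd}

A \emph{frame} is a pair of null vectors $\ell,\bar\ell\in V$ with $\ell\cdot\bar\ell=1$. Let $V_\perp\cong\C^8$ be their orthogonal complement. For $v\in V$ put $v^+=v\cdot\ell$ and $v^-=v\cdot\bar\ell$, and let $v^\perp$ be the component of $v$ in $V_\perp$. In this chapter and the next we assume
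\begin{equation}\label{hyp}
k_j^+\ne0,\qquad \varepsilon_j^+=0,\qquad \varphi:=P^+\text{ has simple zeros }x_1,\dots,x_m,
\end{equation}
where $m=2g-2+n$. When all $k_j\ne0$, the first condition holds in a general frame. The second is the usual choice of gauge $\varepsilon_j\sim\varepsilon_j+ck_j$. The third holds for general $p^+$ by Bertini's theorem.

\section{Light-Cone Coordinates}

Let $\rho$ be the primitive of $\varphi$ with $\rho(x_m)=0$. Put $\rho_a=\rho(x_a)$ and $B_I=\oint_{\mathfrak b_I}\varphi$. Near $x_a$ choose a coordinate $w=w_a$ with $\rho=\rho_a+w^2/2$.

Let $X_0$ be the split family over $Y$ attached to $L$, with its punctures at $\vartheta=0$, and extend $w$ to split coordinates $w|\vartheta$. Remove each $x_a$ and glue back a superdisc with coordinates $z|\theta$ by
\begin{equation}\label{glue}
w=z+\theta\zeta_a/z,\qquad \vartheta=\theta+\zeta_a/z,
\end{equation}
where $\zeta_a$ is an odd parameter. This is superconformal, since $Dw=\vartheta D\vartheta$. We obtain a family $X_\zeta$ over $Y\times\C^{0|m}$. Substituting \eqref{glue} shows that $f_0(w)+\vartheta f_1(w)$ is regular at $x_a$ on $X_\zeta$ if and only if
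\begin{equation}\label{reg}
f_0+\zeta_af_1/w\quad\text{and}\quad f_1+\zeta_af_0'/w\quad\text{are holomorphic.}
\end{equation}
In particular $\rho=\rho_a+z^2/2+\theta\zeta_a$ is regular at $x_a$.

Consider the map $\W'\to\oo$, $\mathsf v\mapsto\mathsf v(\rho)$, on $X_\zeta$. At $\zeta=0$ we have $\W'=K^{-1}(-\zz)\oplus L^{-1}(-\zz)$, and on each summand the map is a constant times multiplication by $\varphi$. So it is injective. Its cokernel is $Q=\bigoplus Q_a$, where $Q_a$ is supported at $x_a$ and is free over the base with basis $1,\theta$. We get an exact sequence
\begin{equation}\label{les}
0\to H^0(\oo)\to Q\to H^1(\W')\to H^1(\oo)\to0 .
\end{equation}

\begin{lem}\label{coords}
The functions $B_1,\dots,B_g,\rho_1,\dots,\rho_{m-1}$ are local coordinates on $Y$, and $X_\zeta$ identifies $Y\times\C^{0|m}$ with $\mathfrak Y_L$. Under the isomorphism $\lambda(\W')\cong\lambda(\oo)\otimes(\Ber Q)^{-1}$, the coordinate volume $\vol=[dB\,d\rho\,|\,d\zeta]$ is a numerical constant times $\ee\otimes\bigotimes_a[1|\theta]^{-1}$.
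\end{lem}

\begin{proof}
Let $\partial$ be a vector field on the base. Choose local lifts $\partial_i$ preserving the superconformal structure and the punctures, and local branches $\rho^{(i)}$ of $\rho$. The Kodaira--Spencer class of $\partial$ is represented by $\partial_i-\partial_j$, and
$$
(\partial_i-\partial_j)\rho=\partial_i\rho^{(i)}-\partial_j\rho^{(j)}-\partial(\rho^{(i)}-\rho^{(j)}).
$$
The residues and $\mathfrak a$-periods of $\varphi$ are constant. Hence the $\partial_i\rho^{(i)}$ are regular, and the image of the class in $H^1(\oo)$ has coordinates $\pm\partial B_I$.

Suppose that all $\partial B_I$ vanish. Away from the $x_a$ we can then take the split lift with $\partial_i\rho=0$, and on the glued discs the lift preserving $z|\theta$. So the Kodaira--Spencer class is, up to sign, the image of $(\partial\rho_a\pm\theta\,\partial\zeta_a)_a\in Q$.

At $\zeta=0$ the Kodaira--Spencer map is injective on the tangent space of $Y$. This gives the first claim. The other two now follow from \eqref{les}.
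\end{proof}

The \emph{light-cone projection} $\pr$ is the projection of $Y\times\C^{0|m}$ onto $Y$. It depends holomorphically on $p^+$ and the $k_j^+$.

\section{The Super Mumford Form in These Coordinates}

Let $\sS$ and $\sB$ also denote the $m\times m$ matrices of values of these kernels at the pairs $(x_a,x_b)$, in the coordinates $w_a$, with zero diagonal. Put $\zeta=\mathrm{diag}(\zeta_a)$ and
$$
\Z=\det(1+\zeta\sS\zeta\sB)^{-1}.
$$
At the punctures we use split coordinates $u_j|\vartheta_j$ that do not depend on $\zeta$.

\begin{lem}\label{locality}
There is a nowhere vanishing function $c_L$ on $Y$ such that
$$
\mu(\ee^5)\prod_j[du_j|d\vartheta_j]=c_L\,\Z^4\,\vol .
$$
\end{lem}

\begin{proof}
Let $F$ be one of the sheaves $F_j$ or $\W'$. Write $F(\zeta)$ for its version on $X_\zeta$, and $F(0)$ for its version on $X_0\times\C^{0|m}$. They agree away from the $x_a$. Since \eqref{glue} is meromorphic, their stalks at $x_a$ are two lattices in the same module of meromorphic germs, and they involve no odd parameter other than $\zeta_a$. Hence
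$$
\lambda(F(\zeta))=\lambda(F(0))\otimes\bigotimes_a\mathcal L_a ,
$$
where $\mathcal L_a$ is the relative Berezinian of the two lattices. It is an even line bundle on $Y\times\C^{0|1}$, trivialized along $Y$.

Every even function on $Y\times\C^{0|1}$ comes from $Y$. So the trivialization of $\mathcal L_a$ extends uniquely, and identifies $\lambda(F(\zeta))$ with $\lambda(F(0))$. Call an isomorphism between products of such lines \emph{local} if it is the product of its value at $\zeta=0$ and of isomorphisms between the corresponding products of the $\mathcal L_a$, each defined over $Y\times\C^{0|1}$. For the same reason, a local isomorphism is independent of $\zeta$ under our identifications. The following isomorphisms are local.
\begin{enumerate}
\item Serre duality. It is induced by the residue pairing on meromorphic germs, which does not involve $\zeta$.
\item The isomorphisms obtained from \eqref{step}. Take for $\nu$ a meromorphic section of $L$ with no zero or pole at the $x_a$, regarded as a meromorphic section of $F_1$ on $X_\zeta$. Its divisor is the divisor on $X_0$ plus, for each $a$, a Cartier divisor supported at $x_a$ that involves only $\zeta_a$. The right side of \eqref{step} is a product over the support.
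\item The isomorphism $\lambda(\W')\cong\lambda(\oo)$ given by $\mathsf v\mapsto \mathsf v(\rho)$ and the bases of the $Q_a$. The map on meromorphic germs does not involve $\zeta$, and $Q_a$ involves only $\zeta_a$.
\end{enumerate}
Suppose that $\ee(\zeta)=\Z'\,\ee(0)$. By (1) and (2), $\mu(\ee^5)$ is $\Z'^5$ times its value at $\zeta=0$. By (3) and Lemma \ref{coords}, $\vol$ is $\Z'$ times its value at $\zeta=0$. It remains to show that $\Z'=\Z$.

Let $M$ be the module of multivalued functions $h_0+\vartheta h_1$ on $X_0\times\C^{0|m}$, modulo constants, with at most simple poles at the $x_a$, constant $\mathfrak b$-periods and no $\mathfrak a$-periods. It is free of rank $m|m$. Its coordinates are the residues $\alpha_a,\beta_a$ in
\begin{equation}\label{h}
h_0=-\sum_a\alpha_a\,\partial_w\log E(\cdot,w)\big|_{w=x_a},\qquad h_1=\sum_a\beta_a\,\sS(\cdot,x_a).
\end{equation}
The polar parts in \eqref{reg} define a map from $M$ to a free module of rank $m|m$,
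$$
(\alpha,\beta)\longmapsto(\alpha+\zeta\sS\beta,\ \beta-\zeta\sB\alpha).
$$
The diagonal terms of the kernels can be omitted because $\zeta_a^2=0$.

This two-term complex computes the cohomology of $\oo(\zeta)$ modulo the constants and the $g$ classes used to define $\ee$. Thus $\ee$ is the canonical generator of its determinant. The source does not depend on $\zeta$, and the target is a sum of local terms, so their bases realize our identification. Therefore $\Z'$ is the inverse of the Berezinian of this map, which is $\Z$.
\end{proof}

\section{A Gaussian Integral}

Let $\langle\ \rangle$ be the expectation for Gaussian variables $v_1,\dots,v_m\in V_\perp$ with
\begin{equation}\label{gauss}
\langle v_a\rangle=(P^\perp/dw_a)(x_a),\qquad \mathrm{Cov}(v_a^\iota,v_b^{\iota'})=\delta^{\iota\iota'}\sB_{ab},
\end{equation}
in an orthonormal basis. We apply it only to multilinear expressions, where it is a finite sum of Wick contractions. For an ordered set $R$ of an even number of points, with frames of $L$ at them, and for vectors $v_r\in V_\perp$, put
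$$
\Pf_L(v)=\Pf\big(v_r\cdot v_{r'}\,\sS_L(r,r')\big)_{r,r'\in R}.
$$
For now $R=(x_1,\dots,x_m,z_1,\dots,z_n)$, with the frames $\sqrt{dw_a}$ and $\sqrt{du_j}$.

\begin{prop}\label{reduction}
With a sign that depends only on $g$ and $n$,
$$
\pr_*A_L=\pm\, c_L\,\big\langle\Pf_L(v_1,\dots,v_m,\varepsilon_1^\perp,\dots,\varepsilon_n^\perp)\big\rangle\,e^{\Phi_0}\,dB\,d\rho .
$$
\end{prop}

\begin{proof}
Let $J$ be a scalar source, and let $f_0+\vartheta f_1$ be its function \eqref{split} on $X_0$. Put $v_a^0=f_0'(x_a)$ and $\psi_a^0=f_1(x_a)$. By \eqref{reg}, its function on $X_\zeta$ is obtained by adding \eqref{h} with $\alpha_a=-\zeta_a\hat\psi_a$ and $\beta_a=-\zeta_a\hat v_a$, where
\begin{equation}\label{saddle}
\hat v=v^0+\sB\zeta\hat\psi,\qquad \hat\psi=\psi^0-\sS\zeta\hat v .
\end{equation}
Let $J'$ be a second source. Comparing \eqref{h} with \eqref{split}, we see that the added function contributes $-\sum(\alpha_av_a'^0+\beta_a\psi_a'^0)$ to \eqref{pairing}. Hence
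\begin{equation}\label{change}
(J',J)_\zeta-(J',J)_0=\sum_a\zeta_a\big(\hat\psi_a\,v_a'^0+\psi_a'^0\,\hat v_a\big).
\end{equation}
For the source $J^+$ we have $v^0=0$, because the $x_a$ are zeros of $\varphi$. We also have $\psi^0=0$, because $\varepsilon_j^+=0$. So \eqref{change} vanishes if either source is $J^+$, and only the eight components along $V_\perp$ contribute to $\Phi(\zeta)-\Phi(0)$.

For one such component, let $v_a$ and $\psi_a$ be even and odd Gaussian variables with means $v^0,\psi^0$ and covariances $\sB,\sS$. Equations \eqref{saddle} are the saddle point equations for the quadratic weight $\exp\sum\zeta_a\psi_av_a$. Completing the square gives
$$
\Big\langle\exp\sum_a\zeta_a\psi_av_a\Big\rangle=\Z^{1/2}\exp\tfrac12\sum_a\zeta_a(\hat\psi_av_a^0+\psi_a^0\hat v_a).
$$
The product over the eight components is $\Z^4e^{\Phi(\zeta)-\Phi(0)}$.

Finally, let $\psi$ be a centred $V_\perp$-valued odd Gaussian variable on $R$ with covariance $\sS$. Inserting $\exp\sum\eta_j\varepsilon_j^\perp\cdot\psi(z_j)$ produces the means $\psi_a^0$ and the factor $e^{\Phi(0)-\Phi_0}$; here we use $\varepsilon_i\cdot\varepsilon_j=\varepsilon_i^\perp\cdot\varepsilon_j^\perp$. Thus
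$$
\Z^4e^{\Phi}=e^{\Phi_0}\Big\langle\exp\Big(\sum_a\zeta_a\,v_a\cdot\psi(x_a)+\sum_j\eta_j\,\varepsilon_j^\perp\cdot\psi(z_j)\Big)\Big\rangle .
$$
The coefficient of $\prod\zeta_a\prod\eta_j$ in the bracket is $\pm\langle\Pf_L\rangle$. Now apply Lemma \ref{locality}.
\end{proof}

\chapter{The Sum over Spin Structures}\label{spin}

\section{The Tensor $\PP$}\label{tensor}

Identify $V_\perp$ isometrically with the space of even polynomials in four odd variables $\xi=(\xi_1,\dots,\xi_4)$, with the form
$$
v\cdot v'=\int d^4\xi\;v(\xi)\,v'(i\xi).
$$
It has a basis of monomials $\xi_T$, indexed by the even subsets $T\subset\{1,2,3,4\}$. Let $\sigma$ be the reflection that exchanges $1$ and $\xi_1\xi_2\xi_3\xi_4$ and fixes the other monomials.

Let $R$ be a set of $2d$ distinct points of $C$, with $d\ge g$. Let $\N$ be a line bundle with $H^1(\N)=0$ and a given isomorphism $\N^2\cong K(R)$. Let $\chi_1,\dots,\chi_d$ be a basis of $H^0(\N)$. For $r\in R$, let $\chi\mapsto\chi(r)$ be a linear form whose square is $\Res_r\chi^2$. Define
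\begin{equation}\label{P}
\PP(v)=\int\prod_{i=1}^d d^4\xi^{(i)}\ \prod_{r\in R}v_r\Big(\sum_{i}\chi_i(r)\,\xi^{(i)}\Big),\qquad
\PP^+(v)=\tfrac12\big(\PP(v)+\PP(\sigma v)\big).
\end{equation}
The signs of the forms $\chi(r)$ do not matter, and the basis enters through $(\chi_1\wedge\dots\wedge\chi_d)^4$. The value of $\PP$ on monomials is zero or, up to sign, a product of four maximal minors of the matrix $\chi_i(r)$.

In our application $R$ is the set of zeros and poles of $\varphi$, and $d=g+n-1$. We take $\N=K(\zz)$, with the isomorphism $\chi^2\mapsto\chi^2/\varphi$, and the basis consisting of the $\omega_I$ and the $\varpi_j-\varpi_n$ for $j<n$. Thus
\begin{equation}\label{values}
\chi(x_a)=(\chi/dw_a)(x_a),\qquad \chi(z_j)=(k_j^+)^{-1/2}\Res_{z_j}\chi .
\end{equation}

\section{Riemann's Identity}

\begin{prop}\label{riemann}
For any $(R,\N)$ as above there are nonzero coefficients $c_L'$ with
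$$
\sum_{L\text{ even}}c_L'\Pf_L=\PP^+ .
$$
They are holomorphic in the data. They depend on $\chi_1\wedge\dots\wedge\chi_d$, the order of $R$ and the frames of $L$ at $R$, but not on a homology basis.
\end{prop}

\begin{proof}
Lift $R$ to the universal cover of $C$, and identify points with their Abel images. Let $L_\delta$ be the spin structure of characteristic $\delta$, so that
$$
\sS_{L_\delta}(r,r')=\frac{\theta[\delta](r-r')}{\theta[\delta](0)\,E(r,r')}.
$$
As the lifts vary, $L_0(\frac12\sum r)$ runs over all square roots of $K(R)$. We choose them so that it equals $\N$.

The sections of $\N$ are then the holomorphic forms in $t$ with the same factors of automorphy as
$$
\theta[0]\Big(t+t_2+\dots+t_d-\tfrac12\sum r\Big)\prod_{i\ge2}E(t,t_i).
$$
After scaling, the square of such a form $\chi$ is the differential $\chi^2/\prod_rE(t,r)$. Since the top exterior power of $H^0(\N)$ is a line, there is a constant $\varkappa\ne0$ such that, for every $S\subset R$ with $d$ elements,
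\begin{equation}\label{minor}
\det\big(\chi_i(r)\big)_{r\in S}=\varkappa\;\theta[0]\Big(\sum_Sr-\tfrac12\sum_Rr\Big)\prod_{r<r'\in S}E(r,r')\ \prod_{r\in S}\Big(\prod_{r'\in R\setminus r}E(r,r')\Big)^{-1/2}.
\end{equation}

We test the identity on monomials $v_r=\xi_{T_r}$. Put $q_r=1_{T_r}-(\frac12,\frac12,\frac12,\frac12)$, and $S_A=\{r:A\in T_r\}$ for $A=1,\dots,4$. Each $q_r$ is $\pm$ one of the orthonormal vectors
$$
q^0=\tfrac12(1,1,1,1),\quad q^1=\tfrac12(1,1,-1,-1),\quad q^2=\tfrac12(1,-1,1,-1),\quad q^3=\tfrac12(1,-1,-1,1).
$$
Both $\Pf_L$ and $\PP$ vanish unless $\sum q_r=0$, so assume this. Both $\Pf_L$ and $\PP\prod_{r<r'}E(r,r')$ alternate under simultaneous permutations of the points and the vectors. We may therefore order $R$ so that $T_{2j}$ is the complement of $T_{2j-1}$. Put
$$
\varsigma=\prod_j\xi_{T_{2j-1}}\cdot\xi_{T_{2j}}=\pm1,\qquad u_\alpha=\sum_r(q_r\cdot q^\alpha)\,r,\qquad u_A'=\sum_{S_A}r-\tfrac12\sum_Rr .
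$$

The Pfaffian splits into four blocks, one for each $\alpha$. Fay's determinant formula \cite[Corollary 2.19]{Fay}, applied to each block, gives
\begin{equation}\label{fay}
\theta[\delta](0)^4\,\Pf_{L_\delta}=\varsigma\prod_{\alpha=0}^3\theta[\delta](u_\alpha)\prod_{r<r'}E(r,r')^{q_r\cdot q_{r'}} .
\end{equation}
On the other hand, up to a sign depending only on $d$, $\PP$ is the product of the minors \eqref{minor} for $S_1,\dots,S_4$ and of the signs of the shuffles $(T_{2j-1},T_{2j})$. Write each $E(r,r')$ in \eqref{minor} with its arguments in increasing order. This produces the sign $\prod_j(-1)^{|T_{2j}|/2}$, which combines with the shuffles to give $\varsigma$. The exponent of $E(r,r')$ becomes
$$
|T_r\cap T_{r'}|-\tfrac12|T_r|-\tfrac12|T_{r'}|=q_r\cdot q_{r'}-1 .
$$
Hence
\begin{equation}\label{Ptheta}
\PP\prod_{r<r'}E(r,r')=\pm\varkappa^4\,\varsigma\prod_{A=1}^4\theta[0](u_A')\prod_{r<r'}E(r,r')^{q_r\cdot q_{r'}} .
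\end{equation}

We have $u_A'=\sum_\alpha q_A^\alpha u_\alpha$. Riemann's identity \cite[II.6]{Mum} says that
$$
\sum_{\text{all }\delta}\ \prod_\alpha\theta[\delta](u_\alpha)=2^g\prod_A\theta[0](u_A').
$$
Applying $\sigma$ replaces $u_0$ by $-u_0$ and changes nothing else in \eqref{fay}. So averaging over $\sigma$ removes exactly the odd $\delta$. This proves the identity, with
$$
c'_{L_\delta}=\pm2^{-g}\varkappa^4\,\theta[\delta](0)^4\Big/\prod_{r<r'}E(r,r').
$$

For the last claim, \eqref{fay} and \eqref{Ptheta} give
\begin{equation}\label{ratio}
c_L'\Pf_L=2^{-g}\,\mathcal R_L\,\PP,\qquad \mathcal R_{L_\delta}=\frac{\prod_\alpha\theta[\delta](u_\alpha)}{\prod_A\theta[0](u_A')} .
\end{equation}
Regard $\mathcal R_L$ as a meromorphic function on the connected variety of tuples $(u_0,\dots,u_3,M)$, where $u_\alpha\in\mathrm{Pic}^0C$ and $M^2=K(-\sum u_\alpha)$. In our case $M=\N(-S_1)$. The divisor of $\mathcal R_L$ does not depend on the homology basis. The functions $\mathcal R_L$, taken over all $L$, are linearly independent, because the $\theta[\delta](u_0)$ are. Their sum is $2^g$. These facts determine them, so they are intrinsic.

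Now take $T_r=\{1,2,3,4\}$ on a subset $S$ with $d$ elements, and $T_r=\emptyset$ elsewhere. As $R$ moves, $u_0=2u'_A$ fills an open subset of $\C^g$. So no factor in \eqref{ratio} vanishes for general $R$, and there $c'_L$ is intrinsic. By continuity it is intrinsic everywhere.
\end{proof}

\section{An Expression for the Amplitude}

We return to the zeros and poles of $\varphi$, and compare the two sets of coefficients.

\begin{lem}\label{signs}
There is a numerical constant $C_{g,n}$ such that $c_L=\pm C_{g,n}\prod_j(k_j^+)^{3/2}\,c_L'$, with a locally constant sign that does not depend on $L$.
\end{lem}

\begin{proof}
Put $\gamma_L=c_L\big/\big(c'_L\prod(k_j^+)^{3/2}\big)$. By Lemma \ref{norms} of the Appendix, $|\gamma_L|$ is a numerical constant. Since $\gamma_L$ is holomorphic in $(C,\zz,\varphi)$, it is locally constant.

A change of homology basis multiplies $c_L$ and $c'_L$ by the same factor, namely the fourth power of the factor by which $\omega_1\wedge\dots\wedge\omega_g$ changes. They also transform in the same way under a change of $u_j$, or of the sign of a frame of $L$. Reordering the zeros, replacing $w_a$ by $-w_a$, or changing a square root of $k_j^+$ multiplies $\gamma_L$ by a sign independent of $L$.

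Thus $\gamma_L^2$ is a well defined function of $(C,\zz,\varphi,L)$, and $\gamma_L/\gamma_{L'}$ is a well defined function of $(C,\zz,\varphi,L,L')$. The admissible triples $(C,\zz,\varphi)$ form the complement of a proper analytic subset in a vector bundle over $\mathcal M_{g,n}$. So their monodromy on spin structures is all of $\mathrm{Sp}(2g,\mathbb F_2)$. This group is doubly transitive on the even spin structures \cite[Ch.~V]{Igu}.

It follows that $\gamma_L^2$ is constant, and that $\gamma_L/\gamma_{L'}$ has one value $b$ for all pairs $L\ne L'$. Taking three distinct spin structures gives $b=b^2$, so $b=1$.
\end{proof}

Combining Propositions \ref{reduction} and \ref{riemann} with Lemma \ref{signs}, we obtain our first main result.

\begin{thm}\label{mainA}
Let $g\ge2$ and $n\ge2$, and assume \eqref{hyp}. For the light-cone projection,
\begin{equation}\label{formula}
\sum_{L\text{ even}}\pr_*A_L=\pm C_{g,n}\prod_{j=1}^n(k_j^+)^{3/2}\,
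\big\langle\PP^+(v_1,\dots,v_m,\varepsilon_1^\perp,\dots,\varepsilon_n^\perp)\big\rangle\,e^{\Phi_0}\prod_{I=1}^gdB_I\prod_{a=1}^{m-1}d\rho_a ,
\end{equation}
where $\PP^+$ is given by \eqref{P} and \eqref{values}, and the expectation by \eqref{gauss}. The sign is locally constant. It depends on the order of the zeros and on the choices of $w_a$ and $\sqrt{k_j^+}$.
\end{thm}

This is an equality of differential forms, with no total derivative discarded. Its right side contains no spin structure, and is holomorphic across the vanishing of the theta constants.

\chapter{The Case of at Most Four Punctures}\label{four}

Put $F_j=k_j\wedge\varepsilon_j\in\mathfrak{so}(V)$; the sheaves of Section \ref{mumford} will not appear in this chapter. Let $t_8$ be the symmetric multilinear form with
$$
t_8(F,F,F,F)=\tr F^4-\tfrac14(\tr F^2)^2,
$$
and write $t_8F^4=t_8(F_1,F_2,F_3,F_4)$.

\section{Transverse States}\label{transverse}

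Suppose that all $k_j$ and $\varepsilon_j$ lie in $V_\perp$. Then $\varphi=2\pi i\sum p_I^+\omega_I$ is holomorphic. Assume that its zeros $x_1,\dots,x_{2g-2}$ are simple and distinct from the $z_j$. Define $w_a,\rho_a,B_I$ and $\langle\ \rangle$ as before. Choose holomorphic differentials $\omega_2',\dots,\omega'_g$ with $\varphi\wedge\omega_2'\wedge\dots\wedge\omega_g'=\omega_1\wedge\dots\wedge\omega_g$, and put
$$
\PP_0(v_1,\dots,v_{2g-2})=\int\prod_{i=2}^gd^4\xi^{(i)}\prod_{a=1}^{2g-2}v_a\Big(\sum_{i=2}^g\frac{\omega_i'}{dw_a}(x_a)\,\xi^{(i)}\Big).
$$
Let $\PP_0^+(v)=\frac12(\PP_0(v)+\PP_0(\sigma v))$. For $n=4$ define
\begin{equation}\label{upsilon}
\Upsilon=\big\langle\PP_0^+(v_1,\dots,v_{2g-2})\big\rangle\prod_{I=1}^gdB_I\prod_{a=1}^{2g-3}d\rho_a\prod_{j=1}^4\varphi(z_j).
\end{equation}

To apply Theorem \ref{mainA}, choose nonzero numbers $t_j$ with sum zero. Put $\kappa_j=s^2t_j$ and replace $k_j$ by $k_j+\kappa_j\bar\ell$. The conditions on the external states are preserved, the components along $V_\perp$ are unchanged, and now $k_j^+=\kappa_j$.

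\begin{prop}\label{limit}
For $n\le4$, the right side of \eqref{formula} extends holomorphically to $s=0$. Its value there is zero if $n\le3$. If $n=4$, it is $C_g'\,t_8F^4\,\Upsilon e^{\Phi_0}$ for a numerical constant $C_g'$.
\end{prop}

\begin{proof}
The deformed differential is $\varphi_s=\varphi+\sum\kappa_j\varpi_j$. It has $2g-2$ zeros near the $x_a$, and one zero $x_j'$ near each $z_j$. Let $x$ be the coordinate centred at $z_j$ with $\varphi=dx$. Then
$$
x_j'=-\kappa_j(1+O(s^2)),\qquad \frac{dw}{dx}(x_j')=\frac{i}{\sqrt{\kappa_j}}(1+O(s^2)).
$$
The critical value at $x_j'$ is $\rho(z_j)+O(s^2)$, plus a term that is constant on $Y$. So the volume form in \eqref{formula} is holomorphic in $s$, and tends to $\pm\prod dB_I\prod d\rho_a\prod\varphi(z_j)$. The Gaussian variable at $x_j'$ has mean $i\kappa_j^{-1/2}(k_j+O(s^2))$, and its covariances with the others are $O(s)$. So it contributes the factor $i\kappa_j^{-1/2}$ and, to leading order, the vector $k_j$.

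In \eqref{P} we may use the basis $\varphi_s,\omega_i',\varpi_j-\varpi_n$. Write the odd differential being integrated as
$$
\xi^{(1)}\varphi_s+\sum_{i\ge2}\xi^{(i)}\omega_i'+\sum_j\sqrt{\kappa_j}\,y_j\varpi_j,\qquad y_j\in\C^{0|4}.
$$
The measure in the $y_j$ is $\delta^4(\sum\sqrt{\kappa_j}\,y_j)\prod\kappa_j^{-2}d^4y_j$. By \eqref{values}, the values of this differential are
$$
y_j+\sqrt{\kappa_j}\,\xi^{(1)}\ \text{ at }z_j,\qquad iy_j+O(s)\ \text{ at }x_j',\qquad \sum_{i\ge2}\xi^{(i)}\frac{\omega_i'}{dw_a}(x_a)+O(s)\ \text{ near }x_a .
$$
The last two do not involve $\xi^{(1)}$, since they are taken at zeros of $\varphi_s$.

The explicit powers of $\kappa_j$ multiply to $\prod\kappa_j^{3/2-2-1/2}=\prod\kappa_j^{-1}$. The delta function is divisible by $s^4$, and the integral over $\xi^{(1)}$ gives another factor $s^4$. So the whole expression is $s^{8-2n}$ times a holomorphic function of $s$. This proves the claim for $n\le3$.

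For $n=4$, the terms $O(s)$ may be dropped in the limit. The integral over the $\xi^{(i)}$ with $i\ge2$ then gives $\PP_0$. Write $\beta=\xi^{(1)}$ and $\delta^4(y)=\pm\int d^4\alpha\,e^{\alpha\cdot y}$. The remaining factor is
$$
\prod_j\kappa_j^{-1}\int d^4\alpha\,d^4\beta\prod_{j=1}^4q_j(\sqrt{\kappa_j}\,\alpha,\sqrt{\kappa_j}\,\beta),\qquad
q_j(\alpha,\beta)=\big(e^{\alpha\cdot\xi}e^{\beta\cdot\partial_\xi}\varepsilon_j\big)\cdot k_j .
$$
Each $q_j$ is even, and its constant term $\varepsilon_j\cdot k_j$ vanishes. So only the quadratic parts
$$
q_j^{(2)}=\tfrac12\big((\alpha\cdot\xi+\beta\cdot\partial_\xi)^2\varepsilon_j\big)\cdot k_j\in\textstyle\bigwedge^2\C^8
$$
contribute, and the $\kappa_j$ cancel.

The operators $\xi_A$ and $\partial/\partial\xi_A$ generate the Clifford algebra of $\C^8$. Their commutators span $\mathfrak{so}(8)=\bigwedge^2\C^8$, which acts on $V_\perp$ by a half-spin representation preserving our form. This action is an isomorphism $\mathfrak{so}(8)\cong\mathfrak{so}(V_\perp)$, and $q_j^{(2)}$ is a fixed nonzero multiple of the preimage of $F_j$. Hence $\int\prod q_j^{(2)}$ is a multiple of the polarized Pfaffian of these preimages.

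If $F\in\mathfrak{so}(V_\perp)$ has eigenvalues $\pm f_0,\dots,\pm f_3$, this Pfaffian is proportional to
$$
\prod_A\Big(2\sum_\alpha q^\alpha_Af_\alpha\Big)=\sum_\alpha f_\alpha^4-2\sum_{\alpha<\alpha'}f_\alpha^2f_{\alpha'}^2+8f_0f_1f_2f_3 .
$$
The first two terms are $t_8(F,F,F,F)$. The last polarizes to a multiple of $F_1\wedge F_2\wedge F_3\wedge F_4$, which vanishes because $\sum k_j=0$. Finally, $t_8$ is invariant under $\sigma$, so averaging over $\sigma$ replaces $\PP_0$ by $\PP_0^+$.
\end{proof}

\section{Vanishing and Factorization}

It remains to remove the frame and the poles in $p^+$. The necessary algebra is in the Appendix.

\begin{thm}\label{mainB}
Let $g\ge2$. The following hold for arbitrary projections $\mathfrak Y_L\to Y$ and arbitrary polarizations, near every point of $Y$ outside a proper analytic subset that does not depend on the external states.
\begin{enumerate}
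\item If $n=2$ or $3$ and the $k_j$ span a space of dimension $n-1$, then
$$
\sum_{L\text{ even}}\pr_*A_L\equiv0 .
$$
\item If $n=4$ and $(k_1\cdot k_2)(k_1\cdot k_3)(k_2\cdot k_3)\ne0$, there is a top form $\mathcal S$, polynomial in $p$ and independent of the polarizations, such that
$$
\sum_{L\text{ even}}\pr_*A_L\equiv t_8F^4\;\mathcal S\,e^{\Phi_0}.
$$
\item In case (2), take any frame with all $k_j\in V_\perp$, and any $p^+$ as in Section \ref{transverse}. Then $\mathcal S e^{\Phi_0}-C_g'\Upsilon e^{\Phi_0}=d(\beta e^{\Phi_0})$, where $\beta$ is locally holomorphic in $p^+$ and polynomial in $p^-,p^\perp$.
\end{enumerate}
\end{thm}

\begin{proof}
We work near a point where Lemma \ref{regular} applies. Suppose first that all $k_j$ and $\varepsilon_j$ lie in $V_\perp$, and deform the $k_j$ as above. Write $a(s)e^{\Phi_0}$ for the sum of the $\pr_*A_L$, taken with the given projections. Write $b(s)e^{\Phi_0}$ for the right side of \eqref{formula}. Both $a$ and $b$ are polynomial in $p^-,p^\perp$, with coefficients holomorphic in $(y,p^+,s)$ near $s=0$.

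By Theorem \ref{mainA} and Section \ref{total}, $(a-b)e^{\Phi_0}$ is a total derivative near each point with $s\ne0$. So the normal form of $a-b$, in the sense of Lemma \ref{normal}, vanishes for $s\ne0$. It is holomorphic, so it vanishes at $s=0$ as well. Thus $a(0)$ and $b(0)$ have the same normal form.

Suppose that $n\le3$, or that $n=4$ and $t_8F^4=0$. Then $b(0)=0$ by Proposition \ref{limit}. The normal form of $a(0)$ is polynomial in $p^+$ and vanishes on an open set, so it is zero. By Lemma \ref{normal}, $a(0)e^{\Phi_0}\equiv0$, with a primitive that is polynomial in all of $p$. This conclusion no longer refers to the frame.

For (1), the momenta lie in a nondegenerate subspace $V'$ of dimension at most $4$. The amplitude is multilinear in the $\varepsilon_j$. So we may assume that each $\varepsilon_j$ lies in $V'$ or belongs to a fixed orthonormal basis of its complement. All the states then lie in a nondegenerate subspace of dimension at most $7$, and hence in $V_\perp$ for some frame.

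For (2), the momenta span a nondegenerate space of dimension $3$. Together with general $\varepsilon_2,\varepsilon_3,\varepsilon_4$ they span a nondegenerate space of dimension $6$. Every vector in the complement of that space lies in a nondegenerate plane of the complement. So for every $\varepsilon_1$ there is a frame with all the states in $V_\perp$. The class of the amplitude is linear in $\varepsilon_1$, and we have shown that it vanishes whenever $t_8F^4$ does. Hence its quotient by $t_8F^4$ does not depend on $\varepsilon_1$. By symmetry it depends on no $\varepsilon_j$, and by multilinearity this proves (2).

For (3), choose orthonormal $f,f'\in V_\perp$ orthogonal to the momenta, and take $\varepsilon_1=\varepsilon_2=f$ and $\varepsilon_3=\varepsilon_4=f'$. Then $t_8F^4$ is a nonzero multiple of $(k_1\cdot k_3)(k_2\cdot k_3)$. Now use Proposition \ref{limit} and the equality of the normal forms of $a(0)$ and $b(0)$.
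\end{proof}

\section{Comparison in Genus Two}

As a check on the formula, let $g=2$ and write $\omega'=\omega_2'$. All values at $x_a$ are taken in the coordinate $w_a$. The residue theorem for $\omega'^2/\varphi$ lets us arrange that $\omega'(x_2)=i\,\omega'(x_1)$. Put $h=\omega'(x_1)^4$ and $P_a=P^\perp(x_a)$. Then
$$
\langle\PP_0^+\rangle=h\,(P_1\cdot P_2+8\,\sB_{12}).
$$

Use the $B_I$, $\rho_a$ and $\rho(z_j)$ as coordinates, modulo a common shift of $\rho$. Rauch's formulas \cite{KK} give $\partial_{\rho_a}\Phi_0=\frac12P_a\cdot P_a$, and $\partial_{\rho_a}\omega'(x_b)=\sB_{12}\,\omega'(x_a)$ for $a\ne b$. Hence
$$
(\partial_{\rho_1}-\partial_{\rho_2})(he^{\Phi_0})=\tfrac12h\,(P_1\cdot P_1-P_2\cdot P_2-16i\,\sB_{12})\,e^{\Phi_0}.
$$
So, up to a total derivative, $2i\langle\PP_0^+\rangle$ may be replaced by $h\,(P_1+iP_2)^2$.

The residue theorem for $P^\perp\omega'/\varphi$ gives $\omega'(x_1)(P_1+iP_2)=-\sum_jk_j\,\omega'(z_j)/\varphi(z_j)$. Also, $\omega'(x_1)^2\,dB_1dB_2\,d\rho_1$ is a constant multiple of $\prod_{I\le J}d\Omega_{IJ}$. Put $\Delta_{ij}=\omega_1(z_i)\omega_2(z_j)-\omega_2(z_i)\omega_1(z_j)$. Then $\Upsilon$ becomes a constant times
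$$
\big(k_1\cdot k_2\,\Delta_{14}\Delta_{23}-k_1\cdot k_4\,\Delta_{12}\Delta_{34}\big)\prod_{I\le J}d\Omega_{IJ}.
$$
The expression in parentheses is, up to normalization, the factor $\mathcal Y_S$ of \cite{DP05}.

\appendix
\chapter{Technical Lemmas}

\section{A Computation of Norms}

We use the metrics of Faltings \cite{Fal}. Let $G$ be the Arakelov--Green function, and metrize $\oo(x)$ by $\|1\|=G(\cdot,x)$. Metrize $K$ so that the residue maps $K(x)|_x\to\C$ are isometries, and $L$ so that $L^2\cong K$ is an isometry. For line bundles $M$ on $C$ with admissible metrics, the lines $\lambda(M)$ carry metrics with the following properties.
\begin{enumerate}
\item The isomorphism $\lambda(M)\cong\lambda(M(-x))\otimes M|_x$ is an isometry. Multiplying the metric of $M$ by $a$ multiplies that of $\lambda(M)$ by $a^{\chi(M)}$.
\item If $M$ has no cohomology, the canonical generator of $\lambda(M)$ has norm $\Theta(M)^{-1}$. Here $\Theta(L_\delta(u))=b\,e^{-\pi\,\mathrm{Im}\,u\cdot(\mathrm{Im}\,\Omega)^{-1}\mathrm{Im}\,u}\,|\theta[\delta](u)|$, and $b$ depends only on $C$.
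\end{enumerate}
Serre duality is also an isometry. Indeed, by (1) its norm is the same for all $M$, and for $M=L$ it preserves the canonical generator up to sign.

\begin{lem}\label{norms}
The ratio $|c_L/c_L'|$ is a numerical constant times $\prod_j|k_j^+|^{3/2}$.
\end{lem}

\begin{proof}
For $r\in R$, let $\|r\|$ be the norm at $r$ of the differential of the chosen coordinate. For a set of points $S$, let $G_S$ be the product of $G$ over its unordered pairs. Let $G_{S,S'}$ be the product over $S\times S'$. If $H^1(M)=0$ and $S$ has $h^0(M)$ points, then (1) and (2) give
\begin{equation}\label{plucker}
\big|\det(\chi_i(r))_{r\in S}\big|\prod_{r\in S}h_r=\|\textstyle\bigwedge\chi\|\;\Theta(M(-S))\,G_S .
\end{equation}
Here $\chi$ is a basis of $H^0(M)$, and $h_r$ is the norm of the frame used at $r$.

\smallskip
\emph{The norm of $c_L'$.} Take a general pair $(R,\N)$, and metrize $\N$ so that $\N^2\cong K(R)$ is an isometry. The frame defining $\chi(r)$ then has $h_r^2=\prod_{r'\ne r}G(r,r')$. Use \eqref{ratio} with $T_r=\{1,2,3,4\}$ on $S$ and $T_r=\emptyset$ on $S'=R\setminus S$. Apply \eqref{plucker} to $\N$, and also to $L(S')$ with the basis $\sS(\cdot,r')$. Together with (2), this gives
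\begin{align*}
|\PP|&=\|\textstyle\bigwedge\chi\|^4\,\Theta(\N(-S))^4\,G_{S,S'}^{-2},\\
|\Pf_L|\prod_r\|r\|^{1/2}&=\Theta(L(S-S'))\,\Theta(L)^{-1}\,G_S\,G_{S'}\,G_{S,S'}^{-1},\\
|\mathcal R_L|&=\Theta(L(S-S'))\,\Theta(L)^3\,\Theta(\N(-S))^{-4}.
\end{align*}
Therefore, for all $(R,\N)$ by continuity,
$$
|c_L'|=2^{-g}\,\Theta(L)^4\,\|\textstyle\bigwedge\chi\|^4\,G_R^{-1}\displaystyle\prod_r\|r\|^{1/2}.
$$

Now let $R=\mathbf x\cup\zz$ be the zeros and poles of $\varphi$. For some $a>0$ we have $\|\varphi\|=a\prod_bG(\cdot,x_b)/\prod_jG(\cdot,z_j)$. The metric on $\N$ is $a^{-1/2}$ times the standard metric of $K(\zz)$. Put $H=\|\omega_1\wedge\dots\wedge\omega_g\|$. By (1), and up to a numerical constant, $\|\bigwedge\chi\|=a^{-d/2}HG_\zz$. So
\begin{equation}\label{cprime}
|c_L'|\ \propto\ \Theta(L)^4H^4\,a^{-2d}\,G_\zz^3\,G_{\mathbf x}^{-1}G_{\mathbf x,\zz}^{-1}\prod_b\|x_b\|^{1/2}\prod_j\|z_j\|^{1/2}.
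\end{equation}

\smallskip
\emph{The norm of $c_L$.} On a split curve, $\lambda(F_j)=\lambda(L^j)\otimes\lambda(L^{j+1})^{-1}$. Hence $\|\ee\|\propto H\,\Theta(L)$. Scale $\nu$ so that $\oo(\Delta)\cong L$ is an isometry. Then every step in Section \ref{mumford} is an isometry, so the left side of Lemma \ref{locality} has norm proportional to $\|\ee\|^5\prod\|z_j\|^{1/2}$.

Multiplication by $\varphi$ maps $K^{-1}(-\zz)$ onto $\oo(-\mathbf x)$, and $L^{-1}(-\zz)$ onto $L(-\mathbf x)$. It multiplies norms by $a$, and the Euler characteristics of these two bundles differ by $g-1$. By (1) and Lemma \ref{coords}, $\|\vol\|\propto a^{g-1}\|\ee\|\prod\|x_b\|^{1/2}$. So
\begin{equation}\label{c}
|c_L|\ \propto\ \Theta(L)^4H^4\,a^{1-g}\prod_b\|x_b\|^{-1/2}\prod_j\|z_j\|^{1/2}.
\end{equation}

\smallskip
\emph{The ratio.} Expanding $\|\varphi\|$ at its zeros, where $\varphi=w\,dw$, and at its poles gives
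$$
\prod_b\|x_b\|^2=a^m\,G_{\mathbf x}^2\,G_{\mathbf x,\zz}^{-1},\qquad \prod_j|k_j^+|=a^n\,G_{\mathbf x,\zz}\,G_\zz^{-2}.
$$
Since $1-g+2d-m/2=3n/2$, the quotient of \eqref{c} by \eqref{cprime} is
$$
a^{3n/2}\,G_{\mathbf x,\zz}^{3/2}\,G_\zz^{-3}=\prod_j|k_j^+|^{3/2}.\qedhere
$$
\end{proof}

\section{Normal Forms for Total Derivatives}

\begin{lem}\label{regular}
Let the $k_j\in V_\perp$ satisfy the hypotheses of Theorem \ref{mainB}. For $(C,\zz)$ outside a proper analytic subset independent of the $k_j$ and of the frame, the following form a regular sequence of polynomials in $\phi\in H^0(K)\otimes V_\perp$: the $3g-3$ components of $\phi\cdot\phi\in H^0(K^2)$, and the $n$ linear forms $k_j\cdot\phi(z_j)$.
\end{lem}

\begin{proof}
Homogeneous polynomials form a regular sequence if their zero locus has the expected codimension. This is an open condition, and it suffices to check it on a linear subspace.

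We first show that, for general $C$, the quadrics form a regular sequence on $H^0(K)\otimes U$. Here $U$ is nondegenerate of dimension $5$, or of dimension $3$ if $g=2$. It is enough to treat one stable curve, using its dualizing sheaf.

The graph on $\{0,\dots,g\}$ with edges $IJ$ for $0<|I-J|\le3$ is a triangulation of the sphere. Take the stable curve with rational components whose dual graph is the planar dual of this triangulation. Its differentials have residues $y_I-y_J$ at the nodes, and its quadratic differentials are determined by their double residues. Put $X_I=y_I-y_{I-1}\in U$. The quadrics $(y_I-y_J)^2$ span the same space as
$$
X_I\cdot X_J=e_Ie_J+a_Ib_J+a_Jb_I+c_Id_J+c_Jd_I,\qquad 0\le J-I\le2,
$$
where $e,a,b,c,d$ are coordinates on $U$. Give $e_I,a_I,b_I,c_I,d_I$ the weights $0$, $-2I-1$, $2I$, $-4I-4$, $4I$. The terms of highest weight are $e_I^2$, $a_Ib_{I+1}$ and $c_Id_{I+2}$. These monomials are pairwise coprime, so the sequence is regular. For $g=2$ the variables $c,d$ are not needed.

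Suppose that $n=4$, or that $(g,n)=(2,3)$. We can choose $U\subset V_\perp$ orthogonal to all the $k_j$. The only relation among the $k_j$ is $\sum k_j=0$. So the linear forms are independent unless all the $z_j$ have the same canonical image. Restrict to the sum of $H^0(K)\otimes U$ and an $n$-dimensional space on which the linear forms are independent. The zero locus there has codimension $3g-3+n$.

In the remaining cases $n\le g$. Choose a null vector $b\in V_\perp$ with all $b\cdot k_j\ne0$, and choose $U\subset V_\perp$ orthogonal to $b$. Restrict to $\phi=\phi_U+\beta b$ with $\beta\in H^0(K)$. The quadrics do not involve $\beta$. For general $z_j$, the linear forms impose $n$ independent conditions on $\beta$. Again the codimension is $3g-3+n$.
\end{proof}

Fix a point $y_0$ as in Lemma \ref{regular}, and deform the $k_j$ as in Section \ref{transverse}. Let $\mathcal A$ be one of the following two rings:
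\begin{itemize}
\item the germs of holomorphic functions of $(y,p^+,s)$ at a point $(y_0,p_0^+,0)$;
\item $\oo_{Y,y_0}[p^+]$, with $s=0$.
\end{itemize}
Consider forms on $Y$ with coefficients in $\mathcal A[p^-,p^\perp]$, with the differential $d_\Phi=d+d\Phi_0\wedge$. Let $\mathfrak B$ be a monomial basis of the quotient of $\C[p^-,p^\perp]$ by the polynomials of Lemma \ref{regular} at $y_0$, evaluated on $\phi=\sum p_I^\perp\omega_I$. The set $\mathfrak B$ is infinite.

\begin{lem}\label{normal}
Modulo the image of $d_\Phi$, every top form has a unique representative whose coefficient is a finite $\mathcal A$-linear combination of $\mathfrak B$. We call it the normal form. In the first case, the normal form of a given form vanishes near every sufficiently close point at which that form is $d_\Phi$-exact.
\end{lem}

\begin{proof}
Use coordinates $m_1,\dots,m_{3g-3}$ for $C$, together with the $z_j$. Give $p^-$ and $p^\perp$ degree $1$, $dm_\alpha$ degree $-2$, $dz_j$ degree $-1$, and $\mathcal A$ degree $0$. Then $d_\Phi$ preserves the filtration by degree. Its leading part is the Koszul differential of the polynomials
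$$
\pi i\sum_{I,J}p_I^\perp\cdot p_J^\perp\,\frac{\partial\Omega_{IJ}}{\partial m_\alpha},\qquad 2\pi i\sum_I(k_j\cdot p_I^\perp+\kappa_jp_I^-)\,\omega_I(z_j).
$$
These do not involve $p^+$. By Rauch's formula, at $s=0$ they generate the ideal of Lemma \ref{regular}. So they form a regular sequence at $(y_0,0)$, and hence at all nearby $(y,s)$.

Each graded piece of the Koszul complex is a finite complex of free modules over the local ring in $(y,s)$. At the closed point it is exact except in top degree. So it is split, with free top cohomology. This remains true over $\mathcal A$, where $\mathfrak B$ is a basis of the top cohomology. Subtracting $d_\Phi$-exact terms, one degree at a time, gives existence.

For uniqueness, suppose that a nonzero combination $c$ of $\mathfrak B$ equals $d_\Phi\beta$. If $\beta$ has higher degree than $c$, its leading part is a Koszul cycle, hence a boundary. Subtracting a $d_\Phi$-exact form then lowers the degree of $\beta$. Repeating this, we find that the leading part of $c$ lies in the ideal, which is a contradiction.

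The reduction of a given form has finitely many steps, so it is valid on a neighbourhood. On a smaller neighbourhood, $\mathfrak B$ remains a basis in the finitely many degrees involved, and the sequence remains regular. The uniqueness argument therefore applies at each point of it, which proves the last claim.
\end{proof}

\end{document}
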